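\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\D{{\mathbb D}}
\def\bL{{\mathbf L}}
\def\cS{{\mathcal S}}
\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}
\def\cV{{\mathcal V}}
\def\rH{\mathrm{H}}
\def\Gal{\mathrm{Gal}}
\def\Br{\mathrm{Br}}
\def\NS{\mathrm{NS}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Cl{\mathrm{Cl}}
\def\SO{\mathrm{SO}}
\def\GSpin{\mathrm{GSpin}}
\def\Lie{\mathrm{Lie}}
\def\Fr{\mathrm{Fr}}
\def\rk{\mathrm{rk}\,}
\def\cris{\mathrm{cris}}
\def\ndeg{\overline{\deg}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Uniform bounds for the Brauer group]
{Uniform bounds for the Brauer group of K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

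\begin{document}
\begin{abstract}
Let $k$ be an extension of degree at most $d$ of $\F_p(t_1,\dots,t_m)$.
We show that for every K3 surface $X$ over $k$ the order of the prime-to-$p$
part of $\Br(X)/\Br(k)$ is bounded in terms of $p$ and $d$ alone.
The $p$-primary part is unbounded in general. We bound it too when $p$ is odd,
$X$ is not supersingular, and the Gauss--Manin connection satisfies a
non-degeneracy condition.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $p$ is a prime, possibly $2$, and $k$ is a field of characteristic
$p$. We fix closures $k\subset k^s\subset\bar k$, separable and algebraic, and
put $\Gal(k)=\Gal(k^s/k)$. For a smooth projective variety $X$ over $k$ put
$\bar X=X\times_kk^s$. The image of $\Br(k)$ in $\Br(X)$ is denoted by
$\Br_0(X)$, and the kernel of $\Br(X)\to\Br(\bar X)$ by $\Br_1(X)$. The
prime-to-$p$ part of a torsion abelian group $B$ is denoted by $B(p')$.
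We set $\hat\Z^p=\prod_{q\ne p}\Z_q$.

Suppose that $X$ is a K3 surface. Let $d_X$ be the absolute value of the
discriminant of $\NS(\bar X)$, and let $T=T(\bar X)$ be the orthogonal
complement of $\NS(\bar X)$ in $\rH^2(\bar X,\hat\Z^p(1))$. By the Kummer
sequence and Poincar\'e duality, the prime-to-$p$ part of $d_X$ is the index of
$T$ in its dual lattice $T^\vee$, and
\begin{equation}\label{br}
\Br(\bar X)(p')=(T\otimes\Q)/T^\vee .
\end{equation}

For finitely generated $k$, Skorobogatov and Zarhin \cite{SZ} proved that
$[\Br(X)/\Br_0(X)](p')$ is finite when $p$ is odd, and Ito \cite{Ito} treated
$p=2$. Lazda and Skorobogatov \cite{LS} showed that the $p$-primary part is
also finite unless $X$ is supersingular.

Over number fields of bounded degree, conjectures of Shafarevich and
V\'arilly-Alvarado predict bounds for $d_X$ and $\Br(X)/\Br_0(X)$ that do not
depend on $X$, see \cite{VA,OSZ}. In characteristic $p$, Ambrosi obtained
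uniform bounds for the forms of a fixed surface \cite{Amb1}, and for the
$\ell$-primary part in a fixed one-parameter family \cite{Amb2}. Sajadi's
Frey--Mazur theorem for semistable elliptic curves \cite{Saj}, whose constant
depends on $p$ and the genus of the base, bears on Kummer surfaces of products.
We prove the analogues of both conjectures away from $p$, for all K3 surfaces.

\begin{thm}\label{main}
For every $d\ge1$ there is a constant $c(p,d)$ with the following property.
Let $k$ be an extension of degree at most $d$ of $\F_p(t_1,\dots,t_m)$, where
$m\ge0$, and let $X$ be a K3 surface over $k$. Then the orders of
$$[\Br(X)/\Br_0(X)](p')\quad\text{and}\quad\Br(\bar X)(p')^{\Gal(k)},$$
as well as the prime-to-$p$ part of $d_X$, are at most $c(p,d)$.
\end{thm}

For surfaces that vary in moduli, the constant field may be arbitrary.

\begin{thm}\label{geom}
The same bounds hold when $k$ is an extension of degree at most $d$ of
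$k_0(t)$, where $k_0$ is algebraically closed of characteristic $p$, provided
that $X_{\bar k}$ cannot be defined over $k_0$.
\end{thm}

The $p$-parts are unbounded already for ordinary K3 surfaces over $\F_p(t)$,
see Remark \ref{sharp}. The examples are built from Frobenius twists, and a
differential condition excludes them.

\begin{thm}\label{ppart}
Let $p$ be odd, let $k_0$ be any field of characteristic $p$, and let $k$ be a
separable extension of $k_0(t)$ of degree at most $d$. Let $X$ be a
non-supersingular K3 surface over $k$ with a non-zero regular $2$-form
$\omega$. Write $\nabla$ for the Gauss--Manin action of $d/dt$ on
$\rH^2_{\rm dR}(X/k)$, and assume that $\omega\cup\nabla^j\omega\neq0$ for
some $j$. Then $d_X$ and the order of the whole group $\Br(X)/\Br_0(X)$ are
bounded in terms of $p$ and $d$.
\end{thm}

For $j=2$ the assumption says that the Yukawa coupling is non-zero.
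Our constants are not effective.

The theorems are proved in Section \ref{k3}. A surface with large discriminant
or large Brauer group gives a curve on one fixed Shimura variety. After a
$p$-isogeny, the height of this curve is bounded linearly by its ramification
over the $t$-line and its number of cusps (Sections \ref{av} and \ref{ks}).
For a suitable Hecke translate, both of these quantities are small compared
with the height (Section \ref{ram}). This is a contradiction.

Several ideas come from earlier work. Bakker, Shankar and Tsimerman \cite{BST}
bounded heights up to $p$-isogeny over a fixed punctured curve; we need a
linear bound, and get it by another method. Our operations on crystalline
lattices are of the kind used in \cite{Katz,RZ}. Gonality was controlled through
the diagonals of level covers, over $\mathbb C$, by Bakker and Tsimerman
\cite{BT}, and the logarithmic diagonal is that of Kato and Saito \cite{KS}.
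One Shimura variety serves for all degrees of polarisation, as in \cite{OS}.
Brauer classes are turned into lattices by the $B$-field twist of \cite{HS}.

\section{Abelian varieties}\label{av}

Until the end of Section \ref{ram}, $k_0$ is an algebraically closed field of
characteristic $p$, on which no constant depends. A \emph{curve} is a smooth
connected projective curve over $k_0$ with a finite map to the $t$-line. We
write $\ndeg$ for the degree of a vector bundle divided by the degree of this
map.

Let $B$ be a semistable abelian variety over the function field of a curve $C$
of genus $g$, and let $\Sigma$ be its set of bad places. Let $\D(B)$ be its
contravariant logarithmic Dieudonn\'e crystal \cite[\S\S4--5]{KT}. On a lifting
$(\mathcal C,\tilde\Sigma)$ of $(C,\Sigma)$ to $W(k_0)$, this is a vector
bundle with a logarithmic connection $\nabla$ whose residues are nilpotent. Its
reduction modulo $p$ is an extension of $\Lie(B^\vee)$ by the Hodge bundle
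$\omega_B$.

Let $\cE$ be a direct summand of rank $r$ of the logarithmic $F$-isocrystal
$\End(\D(B))[1/p]$, with Frobenius $\phi$. By Kedlaya's full faithfulness
theorems \cite[Thms. 5.3, 7.3]{Ked}, it is enough to give such a summand over a
dense open subset of $C$.

A \emph{lattice} in $\cE$ is a $\nabla$-stable vector bundle $N$ on
$\mathcal C$ with $N[1/p]=\cE$. Since $\mathcal C$ is a regular surface,
lattices correspond bijectively, preserving inclusions, to $\nabla$-stable
lattices over the local ring of $\mathcal C$ at the generic point of $C$. We
form sums and intersections there. A lattice is a logarithmic crystal, so it
can be pulled back to any finite cover of $C$. We write $\phi N$ for the image
of $\Fr^*N$. The bundle $\bar N=N/p$ has degree $0$, because the residues are
nilpotent. Put
$$\nu(N)=\sup\,(-\ndeg\mathcal Q/\rk\mathcal Q)\ \ge 0,$$
where $\mathcal Q$ runs over the non-zero quotient bundles of the pull-backs of
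$\bar N$ to all finite covers of $C$. This number is unchanged by pull-back.

\begin{lem}\label{nu}
We have $\nu(pN)=\nu(N)$, $\nu(\phi N)=p\,\nu(N)$ and $\nu(N^\vee)\le r\nu(N)$.
If a lattice $N$ is a sum of lattices $N_j$, then $\nu(N)\le\sup\nu(N_j)$.
\end{lem}
\begin{proof}
The equalities are clear. A quotient of $\bar N^\vee$ is dual to a subbundle
$\mathcal F$ of $\bar N$, and
$\ndeg\mathcal F=-\ndeg(\bar N/\mathcal F)\le r\nu(N)$. In the last assertion
finitely many $N_j$ suffice, and $\bigoplus\bar N_j\to\bar N$ is generically
surjective. Hence a quotient bundle of $\bar N$ has a subsheaf of full rank
which is a successive extension of quotient sheaves of the $\bar N_j$.
The same arguments apply on every cover.
\end{proof}

\begin{lem}\label{stab}
Let $R$ be a discrete valuation ring with uniformiser $p$. Let $\theta$ be a
semilinear operator, or a connection along a derivation of $R$, on $R[1/p]^r$.
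If $\theta$ preserves some $R$-lattice, then for every vector $v$ the module
$\sum_{0\le j<r}R\,\theta^jv$ is $\theta$-stable.
\end{lem}
\begin{proof}
The module $P=\sum_{j\ge0}R\,\theta^jv$ is free of rank at most $r$. The spans
of $v,\dots,\theta^jv$ in $P/p$ grow strictly until they fill $P/p$. Now apply
Nakayama's lemma.
\end{proof}

\begin{prop}\label{small}
There is a lattice $N$ in $\cE$ with $\nu(N)\le c(r)(g+|\Sigma|+1)$.
\end{prop}
\begin{proof}
Put $\chi=g+|\Sigma|+1$, and work first on the generic fibre of $\mathcal C$.
Suppose that two consecutive Harder--Narasimhan slopes of $\cE$ differ by more
than $2g-2+|\Sigma|$. Then the corresponding step of the filtration has zero
second fundamental form. It is thus $\nabla$-stable and of positive degree,
which is impossible with nilpotent residues. So all slopes are at least
$-2r\chi$.

Fix a section $P$ of $\mathcal C$ over $W(k_0)$. The bundle
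$\cE((2r+2)\chi P)$ is globally generated; choose sections $e_1,\dots,e_r$
forming a generic basis. By Riemann--Roch there is a section $\partial$ of
$T_{\mathcal C}(-\tilde\Sigma+4\chi P)$ which is non-zero modulo $p$. By Lemma
\ref{stab}, the vectors $\nabla_\partial^je_i$ with $j<r$ span a lattice $N$.
They are global sections of $N(c(r)\chi P)$. Hence $\bar N(c(r)\chi P)$ is
generically generated by global sections, and $\nu(N)\le c(r)\chi$.
\end{proof}

\section{Kuga--Satake varieties}\label{ks}

Let $L=E_8^{7}\oplus U^2$ be the even unimodular lattice of signature $(58,2)$,
with quadratic form $Q(v)=(v,v)/2$ and Clifford algebra $\Cl(L)$. Fix a prime
$\ell\neq p$. Let $\cS$ be the fibre over $\F_p$ of the integral canonical
model of the Shimura variety of $\GSpin(L)$ with principal level $\ell^2$. In
this section $c$ denotes constants depending only on $p$.

We recall the following from \cite{MP16}, \cite{KMP} and \cite[\S4]{AGHM}.
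The smooth variety $\cS$ carries a principally polarised abelian scheme $A$
with a level $\ell^2$ structure and an action of $\Cl(L)$. The resulting map to
the Siegel moduli space is finite and unramified. There are self-dual quadratic
subobjects
$$\bL_q\subset\End(T_q(A))\quad(q\ne p),\qquad \bL_\cris\subset\End(\D(A)).$$
At geometric points they are modelled on $L$ acting on $\Cl(L)$ by left
multiplication. In particular, each of them generates, together with $\Cl(L)$,
the whole endomorphism ring. The $F$-isocrystal $\cL=\bL_\cris[1/p]$ is a direct
summand. The Hodge filtration of $\bL_\cris/p$ consists of an isotropic line
$F^1$ and its orthogonal complement $F^0$, and $\omega_A$ is the kernel of a
generator of $F^1$.

By \cite{MP19}, $\cS$ has a smooth projective compactification $\bar\cS$ whose
boundary has simple normal crossings. Over it $A$ extends to a semi-abelian
scheme, degenerate at every boundary point, and $\D(A)$ and $\cL$ extend
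logarithmically. The line bundle $\det\omega_A$ comes from an ample bundle on
the minimal compactification.

For a field-valued point $x$ of $\cS$, let $\Lambda(x)$ be the lattice of
geometric \emph{special endomorphisms} of $A_x$, those whose realisations lie in
the $\bL_q$ and in $\bL_\cris$. It is even and positive definite. Thanks to the
level structure, all endomorphisms of $A_x$ are defined over the field of
definition of $x$. The locus where $\Lambda(x)$ represents a given integer is
closed. Let $T(x)_q$ be the orthogonal complement of $\Lambda(x)$ in
$\bL_{q,x}$, and put $T(x)=\prod_{q\ne p}T(x)_q$.

Over an algebraically closed field, the crystal $M=\bL_{\cris,x}$ is either
isoclinic or has a Newton--Hodge decomposition \cite[Thm. 1.6.1]{Katz}
\begin{equation}\label{nh}
M=M_-\oplus M_0\oplus M_+
\end{equation}
with slopes $-1/a,\,0,\,1/a$. Here $M_-$ and $M_+$ are dual of rank $a$,
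$\phi M_0=M_0$, and $\phi^{-1}M_-\subset M_-$ has colength one. The
$\phi^{-1}$-stable lattices in $M_-[1/p]$ are the $\phi^jM_-$, $j\in\Z$.

\begin{lem}\label{frob}
Let $z$ be a point of $\cS$ over a finite field. Frobenius has the same
characteristic polynomial on $\cL_z$ and on every $\bL_{q,z}$. This polynomial
has rational coefficients, and its roots other than $1$ are conjugate over $\Q$.
\end{lem}
\begin{proof}
The first part follows an idea of Noot \cite{Noot}. The Frobenius eigenvalues
of $A_z$ are congruent to $1$ modulo $\ell^2$, so they generate a free abelian
group $\Gamma$. In each realisation, the endomorphism algebra of $\rH^1(A_z)$
is a sum of $2^{60}$ copies of the exterior algebra of $\bL$. Hence the product
$\prod(1+[\alpha])\in\Z[\Gamma]$ over the eigenvalues $\alpha$ on $\bL$ is
Galois-invariant and independent of the realisation. This product determines
the $\alpha$. Indeed, order $\Gamma$; as the eigenvalues are symmetric under
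inversion, division by the lowest term leaves
$\prod_{\alpha>1}(1+[\alpha])^2$, from which they are read off in increasing
order.

The $\alpha$ have all complex absolute values $1$ and are units away from $p$.
By Kronecker's theorem, each $\alpha\ne1$ has a conjugate of negative $p$-adic
valuation. The eigenvalues of negative valuation belong to the part of $\cL_z$
of negative slope. That part is simple, so they are conjugate over $\Q_p$.
\end{proof}

The lemma verifies the independence of $\ell$ assumed in the Tate theorem for
special endomorphisms \cite[\S6]{MP15}, \cite[Appendix]{KMP}. That theorem says
that \emph{if $x\in\cS(k)$ with $k$ finitely generated, then no non-zero vector
of $T(x)_q$ is fixed by an open subgroup of $\Gal(k)$.} We also use the theorem
of Zarhin and Mori \cite{MB}: over such a field the Tate modules of abelian
varieties are rationally semisimple, and their Galois-equivariant maps are
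$\ell$-adic combinations of homomorphisms.

If $M$ is isoclinic, then $A_x$ is supersingular and $T(x)=0$. \emph{From now on
all points satisfy $T(x)\ne0$}, unless they arise by specialisation, so that
(\ref{nh}) holds. Put $\bL_{p,x}=M_0^{\phi=1}$. This is a self-dual
$\Z_p$-lattice of endomorphisms of $A_x[p^\infty]$. Let $T(x)_p$ be the
orthogonal complement of $\Lambda(x)$ in it. For every prime $q$, including $p$,
the module $\Lambda(x)\otimes\Z_q$ is saturated in $\bL_{q,x}$. Therefore
\begin{equation}\label{disc}
\Lambda(x)^\vee/\Lambda(x)\cong\prod\nolimits_{q}T(x)_q^\vee/T(x)_q .
\end{equation}

The rank of $L$ was chosen for the sake of the next lemma, which uses that $59$
is prime.

\begin{lem}\label{irr}
Let $x\in\cS(k)$ with $k$ finitely generated and $\rk T(x)=59$. Then every open
subgroup of $\Gal(k\bar\F_p)$ acts irreducibly on
$V=T(x)_\ell\otimes\bar\Q_\ell$.
\end{lem}
\begin{proof}
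Enlarge $k$ so that the Zariski closure $\mathbf G$ of the image of $\Gal(k)$
is connected. It is reductive, and $V$ has no trivial constituent. Spread $V$
out to a lisse sheaf on a smooth variety over a finite field. By theorems of
Deligne \cite{Del} and Drinfeld \cite{Dri}, for each constituent of $V$ and each
$\tau\in\Gal(\bar\Q/\Q)$ there is an irreducible lisse sheaf with the
$\tau$-conjugate Frobenius polynomials. By Lemma \ref{frob} and Chebotarev's
theorem, $\Gal(\bar\Q/\Q)$ therefore permutes the classes of constituents of $V$.

Suppose that this action is not transitive. Then $V=V_1\oplus V_2$, where the
$V_i$ are non-zero, have rational Frobenius polynomials and have no common
constituent. By Lemma \ref{frob}, each Frobenius element is unipotent on $V_1$,
or is unipotent on $V_2$, or has the same set of eigenvalues on
$V_1\oplus\bar\Q_\ell$ as on $V_2\oplus\bar\Q_\ell$. These are closed
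conditions, so one of them holds on all of $\mathbf G$. The first two would give
a trivial constituent. The third implies that $V_1$ and $V_2$ have the same
non-zero weights. The largest of these for a lexicographic order is then the
highest weight of a common constituent, a contradiction.

Thus all constituents have the same dimension, which is $1$ or $59$. A self-dual
sum of an odd number of characters of a connected group contains the trivial
character. So $V$ is irreducible, and $\mathbf G\subset\SO(V)$ is semisimple.
The subgroup $\Gal(k\bar\F_p)$ is normal with abelian quotient, so it is Zariski
dense in $\mathbf G$, and so are its open subgroups.
\end{proof}

In the rest of this section $K=k_0(C)$ is a finite separable extension of
$k_0(t)$ and $x\in\cS(K)$. We say that $x$ has degree at most $[K:k_0(t)]$. Its
\emph{height} is $h(x)=\ndeg\omega_{A_x}$, which is positive unless $x$ is
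constant. An \emph{isogeny} of points is a quasi-isogeny of their abelian
varieties respecting $\cL$ and all $\bL_q\otimes\Q$, $q\ne p$. It is a
\emph{$p$-isogeny} if it is an isomorphism on the Tate modules away from $p$.
A $p$-isogeny preserves $T(x)$.

\begin{lem}\label{const}
If $\Gal(K)$ acts on $T_\ell(A_x)$ through a finite group, then $x$ is constant.
\end{lem}
\begin{proof}
By \cite[Thm. 2.1]{Oort}, $A_x$ is isogenous over $\bar K$ to an abelian variety
$A_0$ defined over $k_0$. By (\ref{nh}), $M$ is spanned by vectors $v$ with
$\phi^av\in\{p^{-1}v,v,pv\}$. By the Dieudonn\'e--Manin classification, these
lie in $\End(\D(A_0))[1/p]$. Up to scaling, $\D(A_x)$ is the only lattice stable
under $M$ and $\Cl(L)$, so it is defined over $W(k_0)$. Hence the image of $x$
in the Siegel moduli space is constant, and so is $x$.
\end{proof}

Call a lattice $N$ in $\cL_x$ \emph{standard} if over $W(\bar K)$ it has the
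form $\phi^jM_-\oplus N_0\oplus\phi^jM_+$ with $\phi N_0=N_0$. We call $j$ its
\emph{shift}. The word ``self-dual'' will include the integrality of $Q$.

\begin{lem}\label{point}
A self-dual standard lattice $N$ over $K$ is the crystal $\bL_{\cris,x'}$ of a
point $x'$ that is $p$-isogenous to $x$ and is defined over a separable
extension of $K$ of degree at most $c$.
\end{lem}
\begin{proof}
We first construct $x'$ over $\bar K$. Replacing $x$ by a Frobenius twist, we may
assume that the shift is $0$. Liftings of a point across a square-zero thickening
correspond to isotropic liftings of $F^1$. An element of $\bL_{p,x}$ lifts if and
only if it is orthogonal to the chosen line \cite[\S4.3]{AGHM}. As $\bL_{p,x}$ is
self-dual, the isotropic lines orthogonal to it form a smooth quadric. So $x$
has a lifting $\tilde x$ over $W(\bar K)$ to which all of $\bL_{p,x}$ lifts.

Self-dual lattices in a quadratic space over $\Q_p$ are conjugate under $\SO$.
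Choose $\gamma\in\GSpin(\bL_{p,x}\otimes\Q)$ carrying $M_0$ to $N_0$. It is a
self-quasi-isogeny of $A_{\tilde x}[p^\infty]$, and it acts on the $p$-adic Tate
module through the spinor similitude group. It therefore defines a Hecke
translate of $\tilde x$ in characteristic zero. This translate has good
reduction, and its reduction is the required $x'$.

Now consider the sublattice of $\D(A_x)[1/p]$ generated from $\D(A_x)$ by the
action of $N$. It is a crystal over a dense open subset of $C$. Being stable
under $N$ and $\Cl(L)$, it becomes a multiple of $\D(A_{x'})$ over $W(\bar K)$.
So it is a Dieudonn\'e crystal, and it comes from a $p$-divisible group by de
Jong's equivalence \cite{dJ}. Hence $A_{x'}$ descends to $K$, with its
polarisation and level structure. It remains to recall that $\cS$ is finite and
unramified over the Siegel moduli space.
\end{proof}

For a standard lattice $N$, let $F^1\subset F^0\subset\bar N$ be the subbundles
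of rank $1$ and corank $1$ that are generically the images of $p\phi^{-1}N$ and
$N\cap\phi^{-1}N$. They are defined over $K$ by Cartier descent. For $N=M$ they
form the Hodge filtration. An inclusion of standard lattices with the same shift
induces generic isomorphisms on $F^1$ and on $\bar N/F^0$.

We say that $N$ is \emph{non-degenerate} if $\nabla^jF^1\not\subset F^0$ for
some $j$. By taking intersections, we see that this property depends only on the
shift of $N$. We call $x$ non-degenerate if $M$ is.

Let $N\subset M$ be standard of shift $0$. By the Clifford relation, $F^0$
preserves $\omega_{A_x}$, while a vector outside $F^0$ maps $\omega_{A_x}$
isomorphically onto $\Lie(A_x^\vee)$ at the generic point. The determinant of
$(\bar N/F^0)\otimes\omega_{A_x}\to\Lie(A_x^\vee)$ gives
\begin{equation}\label{ht}
2h(x)\le-\dim A\cdot\ndeg(\bar N/F^0)\le\dim A\cdot\nu(N).
\end{equation}

A \emph{model} of $x$ consists of the following data: a semistable abelian
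variety $B$ over a finite separable extension $k_0(C_0)$ of $k_0(t)$, a summand
$\cE$ as in Section \ref{av}, and an isogeny $B\to A_x$ over $k_0(t)^s$ taking
$\cE$ to $\cL_x$. Let $\chi(x)$ be the least value of $g(C_0)+|\Sigma|+1$ over
all models. It is invariant under isogeny.

\begin{prop}\label{arak}
{\rm (i)} There is a point $x'$, $p$-isogenous to $x$ and defined over a
separable extension of $K$ of degree at most $c$, with $h(x')\le c\,\chi(x')$.

{\rm (ii)} If $x$ is non-degenerate, then $h(x)\le c\,\chi(x)$.
\end{prop}
\begin{proof}
Fix a model attaining $\chi(x)$, and put $r=60$.

(i) Proposition \ref{small} gives a lattice in $\cL_x$ over a separable
extension of $K$. The sum of its conjugates is a lattice $N$ over $K$ with
$\nu(N)\le c\chi(x)$. We modify $N$ in a bounded number of steps, each of which
preserves such an estimate by Lemma \ref{nu}. Negative powers of $\phi$ require
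a purely inseparable extension. All our operations commute with $\phi$, so this
is repaired by applying a bounded power of $\phi$ to the final result.
Assertions about lattices are checked over $W(\bar K)$.

The four operators $p\phi$, $p\phi^{-1}$, $\psi=p\phi^a$ and $\psi'=p\phi^{-a}$
commute and preserve $M$. Replacing $N$ by $\sum_{0\le j<r}\theta^jN$ for each
of them in turn, we make $N$ stable under all four (Lemma \ref{stab}). Then
$N^\vee$ is stable too. Next replace $N$ by
$\sum_{j\in\Z}(p^jN\cap p^{-j}N^\vee)$. A basis adapted to the pair $N,N^\vee$
shows that now
$$pN^\vee\subset N\subset N^\vee .$$
The Fitting decompositions for $\psi$ and $\psi'$ show that any lattice stable
under both splits according to slopes. On such a lattice $\psi$ is bijective on
the negative part and $\psi'$ on the positive part.

Put $N'=\sum_{0\le j<r}\phi^{-j}N$. Then $N\subset N'\subset p^{-r}N$, whence
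$p^{2r}N'\subset N'^\vee\subset p^{-1}N'$. By Lemma \ref{stab}, the components
$N'_-$ and $N'_0$ are $\phi^{-1}$-stable. Using $\psi\psi'=p^2$, we find
$$N'':=\psi^{2r+1}N'+p^{2r}N'+\psi'^{\,2r+1}N'^\vee
=N'_-\oplus p^{2r}N'_0\oplus(N'_-)^\vee .$$
Thus $N''$ is standard, $Q$ is integral on it, $N''^\vee/N''$ has bounded length,
and $\nu(N'')\le c\chi(x)$.

All maximal lattices in $\bL_{p,x}\otimes\Q$ are isometric, so $(N''_0)^{\phi=1}$
lies in a self-dual one. Over a dense open subset of $C$, the slope zero
subquotient of $\cL_x$ is a unit-root isocrystal, that is, a Galois
representation. Our self-dual lattice lies between the Galois-stable lattice
$(N''_0)^{\phi=1}$ and its dual, so its stabiliser has bounded index. Over a
separable extension of bounded degree we thus get a self-dual standard lattice
containing $N''$, with the same shift. Apply Lemma \ref{point} to it, and then
apply (\ref{ht}) to $x'$ and $N''$.

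(ii) The conjugates of $M$ over $k_0(C_0)$, taken inside $\cE$, are standard.
Their shifts define a continuous homomorphism $\Gal(k_0(C_0))\to\Z$, so they all
vanish. The intersection $N$ of these conjugates is therefore a standard lattice
of shift $0$ defined on $C_0$. It is non-degenerate.

The least $j$ with $\nabla^jF^1\not\subset F^0$ is smaller than $r$, and it gives
a non-zero linear map
$$F^1\longrightarrow(\bar N/F^0)\otimes\Omega^1_{C_0}(\log\Sigma)^{\otimes j}.$$
On the other hand, $\psi'$ induces a non-zero map $F^1\to(\Fr^a)^*F^1$, so
$\deg F^1\ge0$. Hence $-\deg(\bar N/F^0)\le2r\chi(x)$, and (\ref{ht}) applies.
\end{proof}

We also need Hecke translates away from $p$. Put
$\bL_x=\prod_{q\ne p}\bL_{q,x}$, and let $\gamma\in\SO(\bL_x\otimes\Q)$ be such
that $\gamma\bL_x$ is Galois-stable. A lifting of $\gamma$ to $\GSpin$ gives a
point $x'$ and a prime-to-$p$ isogeny identifying $\bL_{x'}$ with $\gamma\bL_x$.
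Only the level structure needs to be trivialised, so $x'$ is defined over a
separable extension of degree at most $c$. This holds over any field. Over $K$,
the points $x$ and $x'$ have the same $h$ and the same $\chi$.

If $\rk T(x)\le21$, then by (\ref{disc}) each $\Lambda(x)\otimes\Z_q$ has a
unimodular orthogonal summand of rank at least $18$. In particular, it contains
a hyperbolic plane.

\begin{lem}\label{genus}
Let $n\ge1$. If $\rk T(x)\le21$ and $\det\Lambda(x)$ is large enough in terms of
$n$, then $x$ has a translate $x'$ with the following property: there is
$\rho\in\Lambda(x')$ with $Q(\rho)=1$ such that $Q>n$ on all non-zero vectors of
$\Lambda(x')\cap\rho^\perp$.
\end{lem}
\begin{proof}
The group $\SO(\Lambda(x)\otimes\hat\Z^p\otimes\Q)$ commutes with the Galois
action. By weak approximation at $p$, translating by its elements realises every
class in the genus of $\Lambda(x)$. This genus represents $1$, so we may assume
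that $\Lambda(x)$ contains $\rho$ with $Q(\rho)=1$. In the same way, keeping
$\rho$, we can replace $\Lambda_1=\Lambda(x)\cap\rho^\perp$ by any lattice in its
genus.

Let $b=\rk\Lambda_1$. By Siegel's formula \cite{Sie}, the weighted average over
this genus of the number of vectors with $Q=m$ is
$$\frac{(2\pi)^{b/2}\,m^{b/2-1}}{\Gamma(b/2)\sqrt{\det\Lambda_1}}\
\prod_q\delta_q(m),$$
where the $\delta_q(m)$ are the local densities. Each $\Lambda_1\otimes\Z_q$ has
a unimodular summand of rank at least $16$, and so splits off $U^4\otimes\Z_q$.
All local densities of $U^4$ are at most $\sum_{j\ge0}q^{-3j}$. Integrating over
the complement gives the same bound for $\delta_q(m)$, so the product is at most
$\zeta(3)$. Since $\det\Lambda_1\ge\det\Lambda(x)/2$, the sum of the averages
over $1\le m\le n$ is less than $1$ once $\det\Lambda(x)$ is large.
\end{proof}

\section{Curves and ramification}\label{ram}

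Let $\bar Y$ be a normal projective variety of dimension $n\ge1$ over
$\bar\F_p$, with a smooth dense open subset $Y$ and an effective Cartier divisor
$E$. Let $\cV$ and $\cV'$ be torsion-free lisse $\Z_\ell$-sheaves on $Y$. For a
geometric point $z$ of $E$, let $Y_z$ be the preimage of $Y$ in the strict
henselisation of $\bar Y$ at $z$.

A \emph{homomorphism along $E$} is a family of maps
$u_z:\cV|_{Y_z}\to\cV'|_{Y_z}$ compatible with specialisation of $z$. We say that
$u$ has \emph{small kernel} if, for every $z$, the kernel of $u_z$ on a geometric
generic stalk contains no non-zero submodule stable under an open subgroup of
$\pi_1(Y)$. It is enough to check this at closed points $z$.

\begin{prop}\label{sparse}
Suppose that $u$ has small kernel. Let $H$ be a big line bundle on $\bar Y$, and
let $\varepsilon>0$. There is a dense open $Y_\varepsilon\subset Y\setminus E$
with the following property. For every curve $y:C\to\bar Y$, over any $k_0$,
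whose generic point maps into $Y_\varepsilon$, and every non-zero section
$\lambda$ of $y^*\cV$ over $k_0(C)$, we have
$$\sum_{s\in C:\ y(s)\in E,\ u_{y(s)}(\lambda)=0}\mathrm{ord}_s(y^*E)\ \le\
\varepsilon\deg y^*H .$$
\end{prop}
\begin{proof}
A multiple of $H$ exceeds any given divisor by an effective one. So we may assume
that $H$ is ample, that $H+E$ is base point free, and that $\varepsilon=1/b$ with
$b\in\Z$. We may also assume that $\lambda$ is primitive, that is, not divisible
by $\ell$.

Let $\Pi$ be the monodromy group of $\cV$, let $z$ be a geometric generic point of
$E$, and let $v$ be a primitive vector. The analytic function
$\gamma\mapsto u_z(\gamma v)$ on $\Pi$ does not vanish on any coset of an open
subgroup, so its zero set has Haar measure $0$. Let $\delta>0$. By Dini's theorem
on the compact set of primitive vectors, there is an $m$ such that, for all such
$v$ and $z$, the proportion of the orbit $\Pi v$ modulo $\ell^m$ killed by $u_z$
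is less than $\delta$.

Let $Y'$ be a connected component of the finite \'etale $Y$-scheme of primitive
sections of $\cV/\ell^m$. Let $\pi:\bar Y'\to\bar Y$ be the normalisation of
$\bar Y$ in $Y'$. At each point of $\pi^{-1}E$, the map $u$ either kills the
tautological section or does not, and this is invariant under specialisation.
The points where it does so therefore form an open and closed part $E'$ of the
Cartier divisor $\pi^*E$. By the choice of $m$, we have
$\pi_*E'\le\delta\deg(\pi)E$ as cycles.

On $E'$, the sheaf $\mathcal O(-E')=\pi^*\mathcal O(-E)$ embeds into $\pi^*H$.
Omitting $\pi^*$, we obtain
\begin{align*}
h^0(\bar Y',jH-jbE')&\ge h^0(\bar Y',jH)-\sum_{0\le i<jb}h^0(E',(j+i)H)\\
&\ge j^n\deg(\pi)\Big(\frac{H^n}{n!}
-\delta\,b(1+b)^{n-1}\frac{E\cdot H^{n-1}}{(n-1)!}\Big)+O(j^{n-1}).
\end{align*}
Choose $\delta$ at the outset so that the bracket is positive. Then a multiple of
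$H-bE'$ is linearly equivalent to an effective divisor. Define $Y_\varepsilon$ by
removing $E$ and the images of these divisors, for the finitely many $Y'$.

The section $\lambda$ lifts $y$ to a map $y':C\to\bar Y'$ for some $Y'$. The sum
in the statement is at most $\deg y'^*E'\le b^{-1}\deg y^*H$.
\end{proof}

\begin{thm}\label{key}
Let $d$ and $c_1$ be given. Consider non-constant points $x$ of degree at most $d$
with $0<\rk T(x)\le21$ and $h(x)\le c_1\chi(x)$. Then $\det\Lambda(x)$ is bounded
in terms of $p$, $d$ and $c_1$.
\end{thm}
\begin{proof}
Suppose not. By Lemma \ref{genus}, after enlarging $d$, there is a sequence of
such points $x_i$, over possibly varying fields $k_0$, with vectors
$\rho_i\in\Lambda(x_i)$ such that $Q(\rho_i)=1$ and the minimum of
$\Lambda(x_i)\cap\rho_i^\perp$ tends to infinity. Choose a non-zero $\lambda_i$
in the latter lattice, and put $h_i=h(x_i)$. We regard $\cS$ as a variety over
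$\bar\F_p$ and pass to subsequences freely.

\smallskip
\emph{Step 1. The limit variety.}
Let $C_i$ be a Galois cover of the $t$-line, of degree at most $d!$, on which
$x_i$ is defined. We may assume that all these covers have the same group $G$.
Consider the $G$-equivariant maps
$$y_i=(x_i\circ\sigma)_{\sigma\in G}:C_i\longrightarrow\bar\cS^G .$$
Take a minimal closed subset of $\cS^G$ containing the image of the generic point
of $C_i$ for infinitely many $i$, and keep only these $i$. This subset is
irreducible and $G$-stable. Each of its dense open subsets contains that image for
all large $i$.

Let $Y$ be its smooth locus, and let $\eta:Y\to\cS$ be the projection indexed by
$1\in G$. We write $A$, $\bL_\ell$, $\cL$ for the pull-backs by $\eta$. Below,
$\bar Y$ denotes a normal projective model mapping to $\bar\cS^G$. We blow it up
and shrink $Y$ as needed, so that the subschemes considered become Cartier
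divisors. The bundle $H=\bigotimes_\sigma\det\omega_{\sigma^*A}$ is big on
$\bar Y$, and $\deg y_i^*H=|G|^2h_i$.

Every $\Lambda(x_i)$ represents $1$, so the lattice $\Lambda$ at the generic point
of $Y$ contains a vector $\rho$ with $Q(\rho)=1$. This lattice embeds isometrically
in $\Lambda(x_i)$ for large $i$. The growth of the minima forces $\Lambda=\Z\rho$
and $\rho\mapsto\pm\rho_i$. Put $\cV=\rho^\perp\subset\bL_\ell$. Then $\lambda_i$
is a section of $y_i^*\cV$. By Lemma \ref{irr}, every open subgroup of $\pi_1(Y)$
acts absolutely irreducibly on $\cV\otimes\Q$.

\smallskip
\emph{Step 2. The number of cusps is $o(h_i)$.}
Let $D=\sum D_j$ be the boundary of $\bar\cS$. A \emph{cusp} is a point $s\in C_i$
with $x_i(s)\in D$. Its \emph{type} is the family of numbers
$a_j=\mathrm{ord}_s(x_i^*D_j)$. Since $H$ is big, $\deg x_i^*D=O(h_i)$. So the
cusps with $\sum a_j>b$ number $O(h_i/b)$, with a constant independent of $b$. It
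is therefore enough to treat one type.

Let $E$ be the pull-back of $\bigcap_{a_j>0}D_j$ to $\bar Y$. The local monodromy
along $D$ is generated by commuting unipotent operators $\tau_j$, so
$u=\prod\tau_j^{a_j}-1$ is a homomorphism $\cV\to\bL_\ell$ along $E$. The operator
$\prod\tau_j^{a_j}$ is the monodromy of a germ of curve on which $A$ degenerates.
It is thus a non-trivial unipotent isometry of $\bL_\ell$, and it cannot fix the
non-degenerate hyperplane $\cV$ pointwise. By irreducibility, $u$ has small kernel.

At a cusp of the given type, $u$ kills $\lambda_i$, because $\lambda_i$ is fixed by
inertia. Proposition \ref{sparse} gives the assertion.

\smallskip
\emph{Step 3. A model of $x_i$.}
Let $G_0$ be the set of $\sigma\in G$ for which there is a quasi-isogeny
$f_\sigma:\sigma^*A\to A$ over $Y$ with the following properties. It is an
isomorphism on $\ell$-adic Tate modules, and it respects $\bL_\ell$, $\cL$, the
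action of $\Cl(L)$, the polarisation and the level structure.

Such an $f_\sigma$ is unique. Indeed, a self-quasi-isogeny of $A$ with these
properties acts by signs on $\cV$ and on $\rho$, and these signs are trivial
because of the level structure. It then commutes with $\bL_\ell$ and $\Cl(L)$, so
it is a scalar. The polarisation and the level structure force this scalar to be
$1$. Hence $G_0$ is a subgroup, and the $f_\sigma$ satisfy the cocycle condition.

Pull the $f_\sigma$ back to $C_i$. By descent up to isogeny \cite[Thm. 8.2]{Rib},
$A_{x_i}$ is isogenous to an abelian variety $B_i$ defined over the function field
of $C_i/G_0$. The summand $\cL$ descends with it. The Galois action on
$T_\ell(B_i)\otimes\Q$ preserves the lattice $T_\ell(A_{x_i})$ and is trivial on it
modulo $\ell^2$. So inertia acts unipotently, and $B_i$ is semistable. Thus $B_i$
is a model of $x_i$. Its bad places lie below cusps, so their set $\Sigma_i$ has
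$o(h_i)$ elements.

\smallskip
\emph{Step 4. The different of $C_i/G_0$ over the $t$-line has degree $R_i=o(h_i)$.}
For $\sigma\ne1$ fixing $s\in C_i$, put
$I_s(\sigma)=\mathrm{ord}_s(\sigma^*w-w)$, where $w$ is a uniformiser at $s$.
Hilbert's formula for the different gives
$$|G_0|\,R_i=\sum_{\sigma\notin G_0}\ \sum_{s=\sigma s}I_s(\sigma).$$
Fix $\sigma\notin G_0$. In particular, $\eta\circ\sigma\ne\eta$.

Blow up $\bar\cS\times\bar\cS$ along all the $D_j\times D_j$, and let $\Delta$ be
the strict transform of the diagonal. Choose local coordinates $w_j$ on $\bar\cS$
adapted to $D$, with pull-backs $w_j'$ and $w_j''$. Then $\Delta$ is cut out by
$w_j'/w_j''-1$ for the boundary coordinates and by $w_j'-w_j''$ for the others.

By Abhyankar's lemma, $T_\ell(A)$ becomes constant over a strict henselisation of
$\bar\cS$ once we adjoin the $\ell$-power roots of the boundary coordinates. The
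units $w_j'/w_j''$ have unique such roots equal to $1$ on $\Delta$. Hence the two
pull-backs of $T_\ell(A)$ are canonically isomorphic along $\Delta$. This
isomorphism respects $\bL_\ell$, $\Cl(L)$, the Weil pairing and the level
structure.

Let $E$ be the pull-back of $\Delta$ under $(\eta\circ\sigma,\eta)$. We get an
isomorphism $\iota:\sigma^*T_\ell(A)\to T_\ell(A)$ along $E$, and a homomorphism
along $E$
$$u:\sigma^*\cV\oplus\cV\to\bL_\ell,\qquad u(v',v)=\iota v'\iota^{-1}-v .$$

We claim that $u$ has small kernel. Suppose that this fails at a closed point $z$.
A non-zero stable submodule of $\ker u_z$ projects injectively to both summands,
with images of finite index by irreducibility. So $\iota_z$ carries $\sigma^*\cV$ to
$\cV$, equivariantly for an open subgroup of $\pi_1(Y)$. It is then equivariant on
$\bL_\ell$. It is equivariant on $T_\ell(A)$ too, by the argument with scalars in
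Step 3.

All our data, including $z$, are defined over a finite field. Being canonical,
$\iota_z$ is also fixed by the decomposition group of $z$, which surjects onto the
Galois group of that field. So $\iota_z$ is fixed by an open subgroup of the
arithmetic Galois group. By the theorem of Zarhin and Mori,
$\iota_z\in\Hom(\sigma^*A,A)\otimes\Z_\ell$. Here all geometric homomorphisms are
defined over $Y$, because of the level structure.

The semi-abelian extensions of $\sigma^*A$ and $A$ have the same fibre $A_z$ at
$z$. Homomorphisms extend over the normal scheme $\bar Y$ \cite[I.2.7]{FC}, and
specialisation embeds $\Hom(\sigma^*A,A)$ in $\End(A_z)$. The element $\iota_z$
specialises to the identity. Hence it is rational: it is a quasi-isogeny $f$.

Moreover, $f$ respects $\cL$. To see this, restrict to a smooth curve mapping to
$\bar Y$, passing through $z$ and meeting $Y$. Since $z\in E$, the two maps to
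$\bar\cS$ agree on the logarithmic point over $z$. So the two logarithmic
Dieudonn\'e isocrystals have the same fibre there, with the same projector onto
$\cL$. On this fibre $f$ commutes with Frobenius and is the identity on the graded
pieces of the weight filtration. These have distinct weights, so $f$ is the
identity on the fibre. The two projectors, compared through $f$, are horizontal
and agree at one point. As the residues are nilpotent, they agree on the curve,
and hence on $Y$. Thus $\sigma\in G_0$, a contradiction. The claim follows.

Now let $s\in C_i$ be fixed by $\sigma$. The equations of $\Delta$ show that
$\mathrm{ord}_s(y_i^*E)\ge I_s(\sigma)$ if $s$ is not a cusp, and that
$\mathrm{ord}_s(y_i^*E)\ge I_s(\sigma)-1$ if it is. If $s$ is not a cusp, then
$\iota$ is the identity of the stalk at $s$, so $u$ kills
$(\sigma^*\lambda_i,\lambda_i)$. The same is true at a cusp with
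$I_s(\sigma)\ge2$. Indeed, $\sigma$ then lifts to an element of wild inertia. This
element multiplies the roots of the $w_j$ by principal units, so transport by it
is $\iota$. Proposition \ref{sparse} and Step 2 now give
$\sum_sI_s(\sigma)=o(h_i)$.

\smallskip
\emph{Step 5. Conclusion.}
By the Hurwitz formula, $g(C_i/G_0)\le R_i$. Therefore
$$h_i\le c_1\chi(x_i)\le c_1(R_i+|\Sigma_i|+1)=o(h_i)+c_1 .$$
So the $h_i$ are bounded, and the integers $R_i$ and $|\Sigma_i|$ vanish for large
$i$. Then $C_i/G_0$ is the projective line and $B_i$ has good reduction everywhere.
Its Tate module is thus constant, and $x_i$ is constant by Lemma \ref{const}. This
contradicts our assumption.
\end{proof}

\begin{cor}\label{cor}
Let $x\in\cS(k)$ with $0<\rk T(x)\le21$. Assume that $k$ is as in Theorem
\ref{main}, or that $k$ is as in Theorem \ref{geom} and $x$ is non-constant. Then
$[T(x)^\vee:T(x)]$ is bounded in terms of $p$ and $d$.
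\end{cor}
\begin{proof}
In the second case, $k$ is separable over $k_0(t)$ once $t$ is replaced by a
suitable $p$-power root. Proposition \ref{arak}~(i) gives a point $x'$ with
$T(x')=T(x)$ to which Theorem \ref{key} applies. Conclude by (\ref{disc}).

In the first case, suppose that $x$ is algebraic over $\F_p$. Its residue field
then has degree at most $d$, which leaves finitely many points of $\cS$. Otherwise,
for some $j$, the point $x$ is not defined over the algebraic closure $k_0$ of
$\F_p(t_i:i\ne j)$. The second case then applies to the extension $kk_0$ of
$k_0(t_j)$.
\end{proof}

\section{K3 surfaces}\label{k3}

We use the Kuga--Satake construction in the following form. It is due to Madapusi
Pera \cite[\S5]{MP15}; for $p=2$ see \cite[Appendix]{KMP} and \cite[\S\S5--6]{IIK}.

\begin{thm}\label{KS}
Let $X$ be a non-supersingular K3 surface over $k$. There are a separable extension
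$k'/k$, of degree bounded in terms of $p$, and a point $x\in\cS(k')$ with the
following properties.

{\rm (i)} There is a $\Gal(k')$-equivariant isomorphism $T(\bar X)\cong T(x)$
changing the sign of the form.

{\rm (ii)} If $x$ is defined over an algebraically closed subfield of $k$, then so
is $X_{\bar k}$.

{\rm (iii)} If $p$ is odd, the orthogonal complement $\mathbf T$ of $\NS(\bar X)$
in the crystal $\rH^2_\cris(X)(1)$ is isomorphic to that of $\Lambda(x)$ in
$\bL_{\cris,x}$. The isomorphism respects Frobenius, the connection and, up to
sign, the form.
\end{thm}

Let us explain why the bound does not depend on the degree of a polarisation. For
every $e$, the primitive lattice $E_8^2\oplus U^2\oplus\langle2e\rangle$ embeds
primitively in $L$, so $L$ can serve as the auxiliary self-dual lattice in the
cited construction. The period map then sends a double cover of the smooth locus of
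the moduli stack to the integral model for $\SO(L)$. Our $\cS$ is a fixed finite
\'etale cover of the special fibre of that model.

For every K3 surface, $\Br_1(X)/\Br_0(X)$ embeds in $\rH^1(k,\NS(\bar X))$. The
order of this group is bounded by an absolute constant, because the finite subgroups
of $\mathrm{GL}_{22}(\Z)$ have bounded order. So only the image of $\Br(X)$ in
$\Br(\bar X)^{\Gal(k)}$ has to be considered.

We shall twist by Brauer classes as follows. Let $e\in\Lambda(x)\otimes\Z_q$ be a
member of a hyperbolic pair. For $\beta\in T(x)_q\otimes\Q$ put
$$\gamma_\beta(v)=v+(v,e)\beta-(v,\beta)e-Q(\beta)(v,e)e .$$
This lies in the special orthogonal group, and
$\gamma_{\beta+\beta'}=\gamma_\beta\gamma_{\beta'}$. It preserves $\bL_{q,x}$ when
$\beta\in T(x)_q$. Hence $\gamma_\beta\bL_{q,x}$ depends only on $\beta$ modulo
$T(x)_q$. For $v\in T(x)_q\otimes\Q$ we have $\gamma_{-\beta}(v)=v+(v,\beta)e$, so
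\begin{equation}\label{twist}
\gamma_\beta\bL_{q,x}\cap(T(x)_q\otimes\Q)=\{v\in T(x)_q:\ (v,\beta)\in\Z_q\}.
\end{equation}
The index of this lattice in $T(x)_q$ is the order of $\beta$ modulo $T(x)_q^\vee$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{geom}]
If $X$ is supersingular, then $T(\bar X)=0$ by the Tate conjecture
\cite{MP15,KMP}, and there is nothing more to prove. Otherwise, replace $k$ by the
field $k'$ of Theorem \ref{KS}, and put $T=T(x)$. Corollary \ref{cor} bounds
$\delta=[T^\vee:T]$, which is the prime-to-$p$ part of $d_X$.

Let $\alpha\in\Br(\bar X)(p')$ be Galois-invariant of order $n$. Using (\ref{br}),
lift it to $T\otimes\Q$, and let $\beta$ be $\delta$ times this lift. Then $\beta$
is Galois-invariant modulo $T$, and its order $n'$ modulo $T^\vee$ is at least
$n/\delta$. The lattice $\gamma_\beta\bL_x$ is Galois-stable, so it defines a
translate $x'$ over an extension of bounded degree. This translate is non-constant
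if $x$ is. By (\ref{twist}),
$$[T(x')^\vee:T(x')]=n'^{\,2}\delta .$$
Corollary \ref{cor}, applied to $x'$, bounds $n'$ and hence $n$. Since $\rk T\le21$,
the order of $\Br(\bar X)(p')^{\Gal(k)}$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ppart}]
The map $\Br(\bar X)\to\Br(X_{\bar k})$ is injective \cite[Thm. 5.2.5]{CTS}, so we
may enlarge $k_0$ and assume that it is algebraically closed. Replace $k$ by $k'$.
The class of $\omega$ spans the Hodge line of $\mathbf T/p$. By Theorem
\ref{KS}~(iii), our assumption therefore says that $x$ is non-degenerate. In
particular, $x$ is non-constant, so the preceding proof bounds the prime-to-$p$
parts.

As $X$ has finite height, we have the following facts \cite[II.5, II.7.2]{Ill}. The
group $\rH^2(X_{\bar k},\Z_p(1))$ is the unimodular lattice of Frobenius invariants
in $\rH^2_\cris(X_{\bar k})(1)$. Its reduction modulo $p^n$ is
$\rH^2(X_{\bar k},\mu_{p^n})$, and $\NS(\bar X)\otimes\Z_p$ is saturated in it. Hence
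the $p$-part of $d_X$ is $[T(x)_p^\vee:T(x)_p]$, and the $p$-primary part of
$\Br(X_{\bar k})$ is $(T(x)_p\otimes\Q)/T(x)_p^\vee$. By (\ref{disc}) we get
$d_X=\det\Lambda(x)$. This is bounded by Proposition \ref{arak}~(ii) and Theorem
\ref{key}.

Let $\alpha\in\Br(X)[p^n]$. Spread $X$ out to a smooth family $\mathcal X$ over an
open curve, so that $\alpha$ comes from $\rH^2_{\rm fl}(\mathcal X,\mu_{p^n})$. The
map $d\log$ to $\rH^2_\cris(\mathcal X/W_n(k_0))$ gives a horizontal section $b$ of
the relative crystalline cohomology modulo $p^n$. The orthogonal projection onto
$\mathbf T[1/p]$, multiplied by $d_X$, is a morphism of crystals to $\mathbf T$.
Applying it to $p^{-n}b$, we obtain $\beta\in\mathbf T[1/p]$, well defined and
horizontal modulo $\mathbf T$. Over $W(\bar k)$ it is congruent modulo $\mathbf T$
to an element of $T(x)_p\otimes\Q$ that represents $d_X\alpha$.

Take $q=p$ in the definition of $\gamma_\beta$. Since $e$ is horizontal and
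$\nabla\beta$ is integral, $\gamma_\beta\bL_{\cris,x}$ is $\nabla$-stable. So it is a
lattice over $k$. Over $W(\bar k)$ it is self-dual and standard of shift $0$, and it
is therefore non-degenerate. By Lemma \ref{point} it is the crystal of a
non-degenerate point $x'$ of bounded degree. Proposition \ref{arak}~(ii) and Theorem
\ref{key} bound $\det\Lambda(x')$.

By (\ref{disc}) and (\ref{twist}), $\det\Lambda(x')=n'^{\,2}d_X$, where $n'$ is the
order of $d_X\alpha$ in $\Br(X_{\bar k})$. So the image of the $p$-primary part of
$\Br(X)$ in $\Br(X_{\bar k})$ has bounded exponent. It has bounded order because
$\rk T(x)_p\le21$.
\end{proof}

\begin{rem}\label{sharp}
Theorem \ref{main} fails for the $p$-parts, and the condition on $\nabla$ cannot be
omitted from Theorem \ref{ppart}. For supersingular Kummer surfaces the
transcendental Brauer group can be infinite \cite{DA,Sko}. The following ordinary
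examples rest on the same two papers.

Let $p$ be odd, let $E$ be an elliptic curve over $\F_p(t)$ with $j$-invariant $t$,
and let $E_n$ be its $n$-th Frobenius twist. The group $\Hom(E,E_n)$ is generated by
an isogeny of degree $p^n$. So $p^n$ divides $d_X$ for the Kummer surface $X$ of
$E\times E_n$.

Next, $E_n[p^n]$ is the direct sum of the kernels of the $n$-fold Frobenius and
Verschiebung. Thus $\End(E_n[p^n])/\End(E_n)$ has an element of order $p^n$. By
\cite[Thm. 1.3 and proof of Thm. 2.1]{Sko}, it gives a class in $\Br(E_n\times E_n)$
of order $p^n$ over the algebraic closure, where $[-1]$ acts trivially
\cite[Lemma 3.1]{Sko}. Its corestriction to the Kummer surface of $E_n\times E_n$
has order $p^n$ modulo $\Br_1$.
\end{rem}

\end{document}
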